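\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{propo}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\id}{id}

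\title[Multiplicative chaos for polynomials in Gaussian matrices]{Multiplicative chaos for arbitrary polynomials in Gaussian matrices and application to the maximum of the characteristic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For any noncommutative polynomial $P$ with complex or matrix coefficients and any family $X$ of independent $N\times N$ GUE matrices, we prove that the planar measure with density $|\det(z-P(X))|^\gamma/\E|\det(z-P(X))|^\gamma$ converges to a Gaussian multiplicative chaos, in the whole subcritical phase. This covers all $*$-polynomials in Ginibre and Gaussian elliptic matrices. Inside the limiting spectrum and off an algebraic curve, the underlying field has the singularity of the Gaussian free field, with an integer multiplicity which is one for non-composite scalar polynomials. We also obtain a Fisher--Hartwig factorization of the joint moments and Gaussian fluctuations of the eigenvalues on every mesoscopic scale. As an application, we find the leading order of the maximum of the characteristic polynomial and prove a freezing transition.
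\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the fluctuations of the characteristic polynomial of a non-Hermitian matrix $P(X)$, where $P$ is an arbitrary noncommutative polynomial and $X=(X_1,\dots,X_d)$ is a family of large independent GUE matrices. It then applies these results to the extreme values of this characteristic polynomial.

Far from the spectrum, fluctuations are well understood. Second order freeness \cite{MS} describes the traces of the powers of $P(X)$. Benaych-Georges, C\'ebron and Rochet \cite{BCR} described general linear functions of unitarily invariant matrices, and derived from this the fluctuations of the outliers of elliptic matrices. To reach eigenvalues, these methods expand the resolvent in a power series, so they stop at the spectral radius.

Inside the spectrum, even the law of large numbers is recent. After the works of Cook, Guionnet and Husson \cite{CGH} and of Han \cite{Han1} on Ginibre matrices, Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} proved, for every $P$, that $N^{-1}\log|\det(z-P(X))|$ converges to the logarithmic potential $U(z)$ of the Brown measure of the free limit. Han \cite{Han2} extended this to Wigner matrices with bounded densities. Our object is the unnormalized error
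\begin{equation}\label{hN}
h_N(z):=\log|\det(z-P(X))|-NU(z).
\end{equation}
Suppose, to simplify, that $P$ is scalar and not of the form $F(Q)$ with $F\in\C[t]$ of degree at least two. We prove that for every $0<\gamma<2\sqrt2$,
$$
\frac{e^{\gamma h_N(z)}}{\E e^{\gamma h_N(z)}}\,dz\quad\text{converges in law to a Gaussian multiplicative chaos}
$$
(Theorem \ref{th:chaos}). We also prove that on any closed disc which lies in the limiting spectrum and avoids a certain algebraic curve,
$$
\max h_N=\Big(\frac1{\sqrt2}+o(1)\Big)\log N
$$
(Theorem \ref{th:max}). Neither constant depends on $P$. For composite or matrix-valued polynomials, they are modified by an explicit integer.

These statements belong to a line of research started by the conjectures of Fyodorov, Hiary and Keating \cite{FHK}; see \cite{We,CFLW} for unitary and Hermitian matrices. In the plane, the Gaussian free field was found by Rider and Vir\'ag \cite{RV} for Ginibre matrices, and then for random normal matrices \cite{AHM}, i.i.d.\ matrices \cite{CES1,CES2} and products \cite{KOV}. The moments and the maximum of the characteristic polynomial of a Ginibre matrix were obtained in \cite{WW} and \cite{La}, and the maximum for i.i.d.\ matrices in \cite{CL1}. The results closest to ours are the convergences to the chaos proved by Bourgade, Dubach, Hartung and Keles \cite{BDHK} for random normal matrices and by Cipolloni and Landon \cite{CL2} for one i.i.d.\ matrix.

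The first of these two models is determinantal, and in the second the singular values can be made to follow a Dyson Brownian motion. A general polynomial has neither structure, and its Dyson equation satisfies no a priori stability assumption. Our proof has three steps. We first bound the log-determinant of any Gaussian pencil, with no hypothesis on its coefficients. We then show by an algebraic argument that, off a curve, the only unstable direction of the Dyson equation is the one forced by symmetry. Lastly, we write $e^{\gamma h_N(z)}/\E e^{\gamma h_N(z)}$ as an exact exponential martingale and compute the brackets of these martingales. The law of the small singular values is never identified.

Several tools come from earlier work. Stochastic characteristics appear in \cite{HL,SW}, and were applied to non-Hermitian determinants in \cite{BCH,CL1}. The control of singular vectors by products of two resolvents follows \cite{CES1,CES2,CEHS}. The reduction to irreducible pencils and the covering argument of the appendix are adapted from \cite{Han1}, and the anti-concentration of logarithmic derivatives is used in \cite{Han2}. The martingale representation is F\"ollmer's \cite{Fo}. The truncated second moment is in the spirit of \cite{Be,LOS}, and the passage from the chaos to the maximum is that of \cite{CFLW}.

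Section \ref{sec:main} contains the statements and Section \ref{sec:proofs} the proofs. One covering estimate is postponed to the appendix.

\medskip
\noindent{\bf Notation:} $dz$ is the planar Lebesgue measure, $M_n$ is the space of complex $n\times n$ matrices, $\|\cdot\|$ is the operator norm, $\re Q=(Q+Q^*)/2$ and $\im Q=(Q-Q^*)/2\ii$. We set $\tr=N^{-1}\Tr$, whatever the size of the matrix, and $\|Q\|_p=(\tr|Q|^p)^{1/p}$. For $Q\in \C^{n\times n'}\otimes M_N$ we set $\av Q=(\id\otimes\tr)Q$, and we identify $b$ with $b\otimes1$. The constants $c,C>0$ do not depend on $N$. We write $\xi=O_*(\zeta)$ if for each $D$ there is $C$ such that $\PP(\|\xi\|>C\zeta)\le N^{-D}$ for large $N$, uniformly in the parameters. We write $\xi\prec\zeta$ if $\xi=O_*(N^\delta\zeta)$ for all $\delta>0$.

\section{Main results}\label{sec:main}

\subsection{The limiting covariance}
Let $X_1,\dots,X_d$ be independent $N\times N$ GUE matrices with entries of variance $1/N$. Let $x=(x_1,\dots,x_d)$ be a standard free semicircular family in a von Neumann algebra with faithful trace $\tau$. Let $P$ be any $r\times r$ matrix of noncommutative polynomials in $d$ variables with complex coefficients. We define $h_N$ by \eqref{hN}, with
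$$U(z):=(\Tr\otimes\tau)\log|z-P(x)|.$$

For a tuple $a=(a_1,\dots,a_d)\in M_m^d$, put $a^*=(a_1^*,\dots,a_d^*)$ and $L_a(X)=1+\sum_ia_i\otimes X_i$. We call $a$ \emph{irreducible} if $a\ne0$ and the $a_i$ have no common invariant subspace other than $0$ and $\C^m$. We write $a\sim a'$ for simultaneous similarity. As shown in Section \ref{sec:structure}, on the plane deprived of finitely many half-lines there is a factorization
\begin{equation}\label{factor}
\det(z-P(X))=\det(z-P(0))^N\prod_{j}\big(\det L_{a^j(z)}(X)\big)^{n_j},
\end{equation}
valid for all matrices $X$ of all sizes. Here the $n_j$ are positive integers, and the finitely many tuples $a^j(z)$ are irreducible, pairwise non-similar, holomorphic and algebraic in $z$.

To an irreducible tuple $a$ we attach
$$
A_0=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad A_i=\begin{pmatrix}0&a_i\\a_i^*&0\end{pmatrix},\qquad \cS[\xi]=\sum_{i=1}^dA_i\xi A_i .
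$$
For $\eta>0$, let $M=M(a,\eta)$ be the unique solution \cite{HRS} of the Dyson equation
\begin{equation}\label{dyson}
M^{-1}=A_0+\ii\eta-\cS[M],\qquad \im M<0 .
\end{equation}
It has a limit $M(a,0)$ as $\eta\downarrow0$ (Section \ref{sec:pencils}). Objects attached to a second tuple $a'$ carry a prime. For $s\in[0,1]$ we define
$$
\cT_{a,a'}:\xi\longmapsto\sum_{i=1}^dM(a,0)A_i\,\xi\,A_i'M(a',0),\qquad
\cC_s(a,a'):=-\tfrac14\log|\det(1-s\cT_{a,a'})|,
$$
$$
\cC_s(z,w):=\sum_{j,k}n_jn_k\,\cC_s\big(a^j(z),a^k(w)\big).
$$

\begin{propo}\label{pr:structure}
There are an open set $\cR\subset\C$, whose complement is contained in a real algebraic curve, and a bounded, locally constant function $\kappa:\cR\to\{0,1,2,\dots\}$, with the following properties.
\begin{itemize}
\item[(i)] For $z\in\cR$, we have $\kappa(z)\ge1$ if and only if $z$ is in the spectrum of $P(x)$.
\item[(ii)] $U$ is real analytic on $\cR$, and $\cC_s$ is real analytic on $\cR^2$ for $s<1$.
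\item[(iii)] Each point of $\cR$ is the center of a closed disc in $\cR$, called a \emph{small disc}, on which $\cC_1(z,w)+\frac\kappa2\log|z-w|$ extends to a real analytic function and, uniformly in $s\in[0,1]$,
$$\cC_s(z,w)=-\frac\kappa4\log\big(1-s+|z-w|^2\big)+O(1).$$
\item[(iv)] If $r=1$ and $P$ is \emph{non-composite}, i.e.\ not of the form $F(Q)$ with $F\in\C[t]$ and $\deg F\ge2$, then $\kappa\le1$.
\end{itemize}
\end{propo}

\subsection{Convergence to the multiplicative chaos}
We shall see that there is a centered Gaussian process $(\mathfrak h_s(z))_{s<1,\,z\in\cR}$ with covariance $\cC_{s\wedge s'}(z,w)$. It has independent increments in $s$. Following Kahane \cite{Ka}, its multiplicative chaos is the limit of a positive martingale:
$$
\mu_\gamma:=\lim_{s\uparrow1}\mu_{\gamma,s},\qquad \mu_{\gamma,s}(dz):=\exp\Big(\gamma\mathfrak h_s(z)-\frac{\gamma^2}2\cC_s(z,z)\Big)dz .
$$

\begin{theo}\label{th:chaos}
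Let $\gamma>0$ and let $\mathcal O\subset\C$ be an open set such that $\kappa\gamma^2<8$ on $\mathcal O\cap\cR$. Then $\E\mu_\gamma(dz)=dz$ on $\mathcal O$ and, as $N\to\infty$,
$$
\frac{|\det(z-P(X))|^\gamma}{\E|\det(z-P(X))|^\gamma}\,dz\ \longrightarrow\ \mu_\gamma
$$
in law, for the vague topology of measures on $\mathcal O$.
\end{theo}

\begin{rem}
On a small disc, $\mu_\gamma$ is the usual chaos of the log-correlated field with covariance $\cC_1$, which does not depend on the way the field is regularized \cite{Sh}. By Proposition \ref{pr:structure}(iii), the condition $\kappa\gamma^2<8$ describes the whole subcritical phase. The set $\mathcal O$ may contain the edge and the singular points of the spectrum.
\end{rem}

\subsection{Joint moments and mesoscopic fluctuations}

\begin{theo}\label{th:moments}
Fix $\gamma_0>0$, $k\ge2$ and $\alpha\in(0,1/2)$.
\begin{itemize}
\item[(i)] Uniformly in $\gamma\in[0,\gamma_0]$ and for $z$ in compact subsets of $\cR$,
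$$\E e^{\gamma h_N(z)}=N^{\kappa(z)\gamma^2/8+o(1)}.$$
\item[(ii)] There is $c>0$ such that, uniformly for $\gamma_1,\dots,\gamma_k\in[0,\gamma_0]$ and for points $z_1,\dots,z_k$ of a given small disc at mutual distances at least $N^{-1/2+\alpha}$,
$$
\E\prod_{l=1}^k\frac{e^{\gamma_lh_N(z_l)}}{\E e^{\gamma_lh_N(z_l)}}=\big(1+O(N^{-c})\big)\exp\Big(\sum_{l<l'}\gamma_l\gamma_{l'}\,\cC_1(z_l,z_{l'})\Big).
$$
The same holds for any fixed points of $\cR$ such that $\cC_1(z_l,z_{l'})<\infty$ for $l\ne l'$.
\end{itemize}
\end{theo}

\begin{cor}\label{cor:meso}
Let $z_0\in\cR$, let $f\in C^2_c(\C)$ be real, and let $\delta_N\to0$ with $\delta_N\ge N^{-1/2+\alpha}$ for some $\alpha>0$. If $(\lambda_i)$ are the eigenvalues of $P(X)$, then $\sum_if((\lambda_i-z_0)/\delta_N)$, centered by its expectation, converges in law to a centered Gaussian variable with variance
$$\frac{\kappa(z_0)}{4\pi}\int|\nabla f|^2dz .$$
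\end{cor}

\subsection{Maximum of the characteristic polynomial}

\begin{theo}\label{th:max}
Let $D\subset\cR$ be a closed disc contained in the spectrum of $P(x)$, and let $\kappa\ge1$ be the value of the multiplicity on $D$. Then, in probability,
$$
\frac{\max_Dh_N}{\log N}\longrightarrow\sqrt{\frac\kappa2},
\qquad
\frac{\log\int_De^{\gamma h_N}dz}{\log N}\longrightarrow
\begin{cases}\kappa\gamma^2/8&\text{if }0<\gamma\le\sqrt{8/\kappa},\\ \gamma\sqrt{\kappa/2}-1&\text{if }\gamma\ge\sqrt{8/\kappa}.\end{cases}
$$
\end{theo}

\subsection{Polynomials in Gaussian elliptic matrices}
A Gaussian elliptic matrix of parameter $\rho\in(-1,1)$, as in \cite{BCR}, has after normalization the law of $Y=\sqrt{(1+\rho)/2}\,X_1+\ii\sqrt{(1-\rho)/2}\,X_2$. The change of variables from $(X_1,X_2)$ to $(Y,Y^*)$ is linear and invertible, so the results above give the following.

\begin{cor}
Consider a non-composite scalar polynomial in independent Gaussian elliptic matrices and their adjoints. The convergence of Theorem \ref{th:chaos} holds on the whole plane for all $\gamma\in(0,2\sqrt2)$, and the first limit in Theorem \ref{th:max} is $1/\sqrt2$.
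\end{cor}

Examples are $Y^2+Y^*$, $Y_1Y_2\cdots Y_k$ and $Y_1Y_2+Y_2Y_1$.

\begin{rem}
We only treat complex Gaussian entries. We do not identify the factor $N^{o(1)}$ in Theorem \ref{th:moments}(i), which is known for Ginibre matrices \cite{WW}. Theorem \ref{th:max} says nothing about the values of $h_N$ near the exceptional curve.
\end{rem}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Preliminary result}
We realize $X_i$ as $X_i(1)$, for independent Hermitian Brownian motions $(X_i(s))_{s\in[0,1]}$ with filtration $(\mathcal F_s)$, and write $\E_s=\E[\,\cdot\,|\mathcal F_s]$. Brackets of martingales are denoted by $[\cdot,\cdot]$. Two standard facts are used without comment. First, our resolvents are $N^C$-Lipschitz in $(s,X(s))$, so that an $O_*$ estimate on them at fixed times holds at all times simultaneously. Second, if a continuous martingale starts at $0$ and has bracket $O_*(\zeta^2)$ with $\zeta$ deterministic, then its supremum is $O_*(\zeta\sqrt{\log N})$.

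In this subsection, $A_1,\dots,A_d\in M_n$ are arbitrary Hermitian matrices, $\cS[\xi]=\sum A_i\xi A_i$ and $H_s=\sum A_i\otimes X_i(s)$. For two such families, It\^o's rules are
$$
dH\,Q\,dH'=\sum_iA_i\av QA_i'\,ds,\qquad \Tr(Q\,dH)\Tr(Q'dH')=\cB(Q,Q')\,ds,
$$
where $\cB(Q,Q')=\sum_i\tr(D_iD_i')$ and $D_i=(\Tr\otimes\id)(QA_i)$. Expanding in blocks, we get
\begin{equation}\label{Btrace}
\cB(Q,Q')=\text{trace of the linear map }\ \xi\mapsto\sum_iA_i\av{Q\xi Q'}A_i' .
\end{equation}
In particular $|\cB(Q,Q')|\le C\min(\|Q\|_2\|Q'\|_2,\|Q\|_1\|Q'\|)$.

For $b\in M_n$ with $\im b>0$, let
$$G_s(b)=(b+H_s)^{-1},\qquad g_s(b)=\av{G_s(b)},\qquad m_s(b)=(\id\otimes\tau)\Big(b+\sqrt s\sum A_i\otimes x_i\Big)^{-1}.$$
Then $m=m_s(b)$ is the unique solution of $m^{-1}=b-s\cS[m]$ with $\im m<0$ \cite{HT,HRS}. With the principal logarithm, put
\begin{equation}\label{phi}
\varphi_s(b):=(\Tr\otimes\tau)\log\Big(b+\sqrt s\sum A_i\otimes x_i\Big)=\Tr\log m^{-1}+\frac s2\Tr(m\cS[m]).
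\end{equation}
The two expressions agree because both have differential $\Tr(m\,db)$ and equal $\Tr\log b+o(1)$ at $\ii\infty$. The second one gives $\partial_s\varphi=-\frac12\Tr(m\cS[m])$. Let
$$u_s(b):=\Tr\log(b+H_s)-N\varphi_s(b).$$
This function is holomorphic in $b$, and $u_0=0$. Along any adapted $C^1$ path $b_s$, It\^o's formula gives
\begin{equation}\label{itou}
du_s(b_s)=\Tr(G\,dH)+N\Tr\Big((g-m)\big(\dot b_s-\tfrac12\cS[g+m]\big)\Big)ds .
\end{equation}

\begin{propo}\label{pr:uniform}
Fix $D,\theta>0$. If $\|A_i\|$ and $\|b\|$ are bounded and $\im b\ge\eta$ with $N^{-D}\le\eta\le1$, then $\E e^{\theta|u_s(b)|}\le N^C$ for all $s\in[0,1]$ and $N\ge 2$.
\end{propo}

\begin{proof}
By scaling, we may take $s=1$. Consider the random holomorphic vector field $v_s=\frac12\cS[g_s+m_s]$. For a deterministic $b_0$ in
$$\mathcal W=\{b_0:\ \im b_0>\eta/2,\ \|b_0\|\le C_0/\eta\},$$
solve $\dot b_s=v_s(b_s)$ until the first time $\rho$ at which either $s=1$ or the least eigenvalue of $y_s=\im b_s$ equals $\eta/2$. By \eqref{itou}, $u_s(b_s)$ is a martingale up to time $\rho$.

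We have $D_i=(\Tr\otimes\id)(y^{1/2}GA_iy^{-1/2})$ and $G^*yG=-\im G$. The Cauchy--Schwarz inequality therefore gives
$$
|\cB(G,G)|\le\cB(G,G^*)\le n\sum_i\|y^{1/2}GA_iy^{-1/2}\|_2^2=n\Tr\big(y^{-1}\cS[-\im g]\big).
$$
By \eqref{Btrace}, $-\cB(G,G)$ is the complex divergence of $b\mapsto\cS[g(b)]$. The same computations hold for $m$, with $\tau$ in place of $\tr$. Hence $\cB(G,G^*)$ and $|\operatorname{div}v_s|$ are both at most $-2n\frac d{ds}\log\det y_s$, whose integral over $[0,\rho]$ is at most $C\log N$. This has two consequences. The real Jacobian of the flow is at most $N^C$, and $\E|e^{\theta' u_\rho(b_\rho)}|\le N^C$ for any fixed $\theta'\in\C$.

Let $\mathcal U$ be the open Hilbert--Schmidt ball with center $b$ and radius $\eta/2$. Since $\im v_s\le0$, the imaginary part increases when the flow is run backwards. So every point of $\mathcal U$ is the position at time $\rho=1$ of a trajectory issued from $\mathcal W$, if $C_0$ is large. By subharmonicity and a change of variables,
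$$
|e^{\theta'u_1(b)}|\le\frac1{|\mathcal U|}\int_{\mathcal U}|e^{\theta'u_1}|\le N^C\int_{\mathcal W}|e^{\theta'u_\rho(b_\rho)}|\,db_0 .
$$
It remains to take expectations and to use $\theta'\in\{\pm2\theta,\pm2\ii\theta\}$.
\end{proof}

By Cauchy's formula and Jensen's inequality, the $k$-th derivatives of $u_s$ at $b$ are $O_*(\eta^{-k}\log N)$. We use this with $k=1$, and with $k=2$ for the direct sum of two families, differentiating in the off-diagonal blocks. If $\im b,\im b'\ge\eta$ and $\|\xi\|\le1$, we get
\begin{equation}\label{locallaw}
g-m=O_*\Big(\frac{\log N}{N\eta}\Big),\qquad \av{G\xi G'}=\vartheta+O_*\Big(\frac{\log N}{N\eta^2}\Big),
\end{equation}
where $\vartheta$ solves the differentiated Dyson equation $\vartheta=m(\xi+s\sum A_i\vartheta A_i')m'$.

\subsection{Irreducible pencils}\label{sec:pencils}
We return to the matrices $A_i$ attached to an irreducible tuple $a$. Constants are uniform on compact sets of irreducible tuples. The tuple $a^*$ is irreducible too. A common kernel is an invariant subspace, so $\sum a_i^*a_i$ and $\sum a_ia_i^*$ are positive definite, that is $\cS[1]\ge c$.

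Write $L=L_a(X)$, $\cH=A_0+H_1$ and $E=1\oplus(-1)$. A matrix is \emph{even} if it commutes with $E$ and \emph{odd} if it anticommutes with $E$. Since $\cH$ is odd, $G=(\cH+\ii\eta)^{-1}$ satisfies $EGE=-G^*$, and so does $M$. Thus their real parts are odd and their imaginary parts are even. Explicitly,
$$
W:=-\im G=W_+\oplus W_-,\qquad W_+=\eta(LL^*+\eta^2)^{-1},\quad W_-=\eta(L^*L+\eta^2)^{-1}.
$$
We prove in the appendix that there is an event $\mathcal G$, invariant under unitary conjugation of $X$ and of probability at least $1-Ce^{-cN}$, on which
\begin{equation}\label{flat}
(\tr W)\,1\le C(\av W+\eta)\qquad\text{for all }\eta>0 .
\end{equation}

Let $0<\eta\le1$, $V=-\im M$ and $\Omega=\im M^{-1}=\eta+\cS[V]$, so that $V=M\Omega M^*=M^*\Omega M$. Letting $N\to\infty$ in \eqref{flat} and applying $\cS$, we obtain $\Omega\ge c\Tr V$. Hence $\|M\|\le C$, and then $\|M^{-1}\|\le C$ by \eqref{dyson}. It follows that
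\begin{equation}\label{bounds}
c\le\hat V:=\frac V{\Tr V}\le C,\qquad c\le\hat\Omega:=\frac\Omega{\Tr V}\le C,\qquad \omega:=\frac\eta{\Tr V}\le C .
\end{equation}
All these quantities are bounded and semi-algebraic in $(a,\eta)$, so they have limits as $\eta\downarrow0$. This defines them at $\eta=0$. We write $\cT^{\eta,\eta'}_{a,a'}$ for the operator $\cT$ built from $M(a,\eta)$ and $M(a',\eta')$.

The next lemma is a version of the usual argument for transfer operators of finitely correlated states \cite{FNW}.

\begin{lem}\label{lem:transfer}
Let $a,a'$ be irreducible and $\eta,\eta'\in[0,1]$.
\begin{itemize}
\item[(i)] For a Hilbert norm which is uniformly equivalent to the usual one, $\cT^{\eta,\eta'}_{a,a'}$ has norm at most $1-c(\omega+\omega')$.
\item[(ii)] If $\cT_{a,a'}\xi=\lambda\xi$ and $\xi=\zeta\hat V'$, then for all $i$,
$$\|(a_i^*\oplus a_i)\zeta-\zeta(a_i'^*\oplus a_i')\|\le C|1-\lambda|^{1/2}\|\zeta\|.$$
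\item[(iii)] If $a'\not\sim a$ and $a'\not\sim a^*$, then $1-\cT_{a,a'}$ is invertible. If $a\not\sim a^*$, the fixed vectors of $\cT_{a,a}$ are even. If moreover $V(a,0)\ne0$, they are multiples of $EV$.
\end{itemize}
\end{lem}

\begin{proof}
Let $(\zeta_1,\zeta)=\Tr(\zeta_1^*\hat\Omega\zeta\hat V')$, with norm $|\cdot|$, and transport this scalar product to $\xi=\zeta\hat V'$. Put $T_i=MA_i$ and $\tilde T_i=M'^*A_i'$. Then $\cT\xi=\sum T_i\xi\tilde T_i^*$, and the scalar product of $\xi_1$ with $\cT\xi$ is $\sum_i(\zeta_1\tilde T_i,T_i\zeta)$. Moreover
$$\sum T_i^*\hat\Omega T_i=\hat\Omega-\omega,\qquad \sum\tilde T_i\hat V'\tilde T_i^*=\hat V'-\omega'M'^*M' .$$
So $\sum|T_i\zeta|^2\le(1-c\omega)|\zeta|^2$ and $\sum|\zeta\tilde T_i|^2\le(1-c\omega')|\zeta|^2$, and (i) follows from the Cauchy--Schwarz inequality.

For an eigenvector, the same relations give $\sum|T_i\zeta-\zeta\tilde T_i|^2\le2(1-\re\lambda)|\zeta|^2$. At $\eta=0$, equation \eqref{dyson} reads $MA_0=1+\sum T_k^2$. Hence
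$$a_i^*\oplus a_i=A_0^{-1}A_i=\Big(1+\sum_k T_k^2\Big)^{-1}T_i,$$
where the inverse is bounded. As $M'^*$ also solves the Dyson equation at $\eta'=0$, the same formula relates $a'$ to $\tilde T$. This proves (ii).

Take now $\lambda=1$. By Schur's lemma, $\zeta=0$ in the first case of (iii). In the second case, $\zeta=\zeta_+\oplus\zeta_-$ with scalars $\zeta_\pm$. If $V\neq0$, then $V>0$ by \eqref{bounds}, and an off-diagonal block of the identity $MA_0\zeta=\zeta M^*A_0$ gives $\zeta_-=-\zeta_+$.
\end{proof}

For any contraction $\cT$ we have $\|(1-s\cT)\xi\|\ge(1-s)\|\xi\|$, and therefore $\|(1-\cT)\xi\|\le2\|(1-s\cT)\xi\|$. So for all $\eta,\eta'$,
\begin{equation}\label{contr}
\|(1-s\cT)^{-1}\|\le C\min\big((1-s)^{-1},\|(1-\cT)^{-1}\|\big).
\end{equation}

We call $a$ a \emph{bulk} tuple if $V(a,0)\ne0$ and $a\not\sim a^*$. In that case $V\ge c$ for $\eta\in[0,1]$, and $L_a(x)$ is not invertible. Moreover, for $s,\eta\in[0,1]$ and $y$ in a compact set of positive definite matrices,
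\begin{equation}\label{stab}
\Tr(Ey\xi)=0\quad\Longrightarrow\quad\|\xi\|\le C\|(1-s\cT^{\eta,\eta}_{a,a})\xi\| .
\end{equation}
This follows by compactness: a nonzero kernel requires $s=1$ and $\eta=0$, it is then spanned by $EV$, and $\Tr(EyEV)>0$. Since $\Tr(EM)=0$ and $(1-\cT^{\eta,\eta}_{a,a})\partial_\eta M=-\ii M^2$, the function $M$ is Lipschitz in $\eta\in[0,1]$.

We call $a$ an \emph{outer} tuple if $V(a,0)=0$ and $1-\cT_{a,a}$ is invertible. In that case $M=M(a,0)$ is Hermitian and $\cT_{a,a}\xi=\sum T_i\xi T_i^*$ is a positive map. Its spectral radius is thus an eigenvalue, so it is smaller than one. Write $x_i=l_i+l_i^*$ with $l_i^*l_j=\delta_{ij}$ on the full Fock space, and let $K=\sum T_i\otimes l_i$. The operator $(K^k)^*K^k$ is the image of $1$ under the $k$-th power of the adjoint of $\cT_{a,a}$, so $K$ has spectral radius smaller than one. Lehner's factorization \cite{Le},
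\begin{equation}\label{fock}
M^{-1}+s\cS[M]+\sqrt s\sum A_i\otimes x_i=(1+\sqrt sK)^*M^{-1}(1+\sqrt sK),
\end{equation}
shows that the left-hand side is invertible for all $s\in[0,1]$. For $s=1$, this means that $L_a(x)$ is invertible. Hence $M$ is Lipschitz in $\eta$, $V\le C\eta$ and $\omega\ge c$. By Lemma \ref{lem:transfer}(i), $(1-s\cT^{\eta,\eta'}_{a,a'})^{-1}$ is bounded as soon as one of the two tuples is outer.

The constants in the last two paragraphs depend on $a$. They are made locally uniform in the next subsection.

\subsection{Proof of Proposition \ref{pr:structure}}\label{sec:structure}
We use three standard facts \cite{BoCR}. Sets and functions defined from semi-algebraic ones by first order formulas are semi-algebraic. A semi-algebraic subset of the plane with empty interior lies in an algebraic curve. A semi-algebraic function on an open subset of the plane is real analytic off such a curve.

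\smallskip\noindent\emph{The factorization.}
By the usual linearization (see e.g.\ \cite[Section 2]{Han2}), $z-P$ is a Schur complement in an affine pencil, the complementary block being unitriangular. The constant term of this pencil has determinant $\det(z-P(0))$. Multiplying by its inverse gives a pencil $L_{a(z)}$ with coefficients in $\C(z)$. Over the algebraic closure of $\C(z)$, we put $a(z)$ in block triangular form, in such a way that each diagonal block is zero or irreducible and that similar blocks are equal. Let $a^j$ be the distinct nonzero blocks and $n_j$ their multiplicities.

By Burnside's theorem and Schur's lemma, irreducibility and non-similarity amount to the non-vanishing of some determinants. So they persist for all but finitely many values of $z$. We remove vertical half-lines issued from these values, from the eigenvalues of $P(0)$, and from the poles and branch points. Then all entries have holomorphic semi-algebraic branches, and \eqref{factor} holds.

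The Fuglede--Kadison determinant is multiplicative, also over the diagonal blocks of a triangular matrix \cite{Br}. With \eqref{phi}, we get
\begin{equation}\label{U}
U(z)=\log|\det(z-P(0))|+\sum_jn_j\Phi^0_{a^j(z)},\qquad \Phi_a^\eta:=-\tfrac12\log|\det M|+\tfrac14\re\Tr(M\cS[M]),
\end{equation}
where $M=M(a,\eta)$. In a finite von Neumann algebra one-sided inverses are inverses, so $z-P(x)$ is invertible if and only if all the $L_{a^j(z)}(x)$ are.

We shall use several times the following fact.
\begin{itemize}
\item[(F)] For an irreducible $a$, only finitely many $z$ satisfy $\det L_{a^j(z)}(Y)=\det L_a(Y)$ for all Hermitian tuples $Y$.
\end{itemize}
Indeed, the identity extends to complex tuples. The matrix $\sum a_i\otimes\bar a_i$ represents the map $\xi\mapsto\sum a_i\xi a_i^*$, which is not nilpotent since $\sum a_ia_i^*>0$. So $\det L_a(Y)=0$ for some multiple $Y$ of $\bar a$. By \eqref{factor}, each such $z$ is an eigenvalue of the matrix $P(Y)$.

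\smallskip\noindent\emph{Off a curve, each factor is bulk or outer.}
Suppose that $a^j(z)\sim a^k(z)^*$ on a disc. Then for Hermitian $Y$, the function $\det L_{a^j(z)}(Y)$ is both holomorphic and antiholomorphic, hence constant. This contradicts (F). So we may remove all points where such a similarity holds.

Suppose next that $a(z)=a^j(z)$ is neither bulk nor outer on a disc. Then
$$M=\begin{pmatrix}0&p^*\\p&0\end{pmatrix},\qquad p^{-1}=1-\sum a_ipa_i,$$
and we may assume that $p(z)$ is continuous. As $T_i=p^*a_i^*\oplus pa_i$, the operator $\cT_{a(z),a(w)}$ preserves each of the four blocks. For $w=z$ it acts on the lower left block by $\xi\mapsto\sum pa_i\xi a_ip$, and it has no fixed vector there by Lemma \ref{lem:transfer}(iii). By the implicit function theorem, $p(z)$ is holomorphic.

Consider the determinants of $1-\cT_{a(z),a(w)}$ on the two diagonal blocks. They are holomorphic in $(\bar z,w)$ and in $(z,\bar w)$ respectively, and their product vanishes for $z=w$. So one of them vanishes on the whole diagonal, and therefore everywhere. By Lemma \ref{lem:transfer}(iii), every $a(w)$ is similar to $a(z)$ or to $a(z)^*$, which contradicts (F). (A related argument proves in \cite{CKMYZ} that the Brown measure has full support.)

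Removing a further curve, we may assume that the type of each factor is locally constant, that $M(a^j(z),0)$ is real analytic, and that the Lipschitz constant of $\eta\mapsto M(a^j(z),\eta)$ is continuous in $z$. Then $M$ is jointly continuous in $z$ and $\eta\in[0,1]$, and all constants of Section \ref{sec:pencils} are locally uniform in $z$. We set
$$\kappa(z):=\sum_{j\,:\ a^j(z)\text{ bulk}}n_j^2 .$$
Properties (i) and (ii) follow.

\smallskip\noindent\emph{The singularity on the diagonal.}
Near a point $(z_0,z_0)$, the operator $1-\cT_{a^j(z),a^k(w)}$ is invertible unless $j=k$ and $a=a^j$ is bulk. Consider this last case. Extend $M$ and $A_i$ holomorphically, treating $z$ and $\bar z$ as independent variables, and do the same for $M'$ and $A_i'$ with $w$ and $\bar w$. The Dyson equations persist. Let $\pi_\pm=(1\pm E)/2$. If $z=w$, then $\pi_+A_i'=A_i\pi_-$ for $0\le i\le d$, whatever $\bar z$ and $\bar w$ are. So $\xi=\pi_-M'-M\pi_+$ satisfies
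$$M^{-1}\xi M'^{-1}=M^{-1}\pi_--\pi_+M'^{-1}=\sum_{i\geq1}A_i\xi A_i' .$$
Thus $\xi$ is fixed by $\cT$. It is nonzero, since it equals $\ii EV$ at the base point. If $\bar z=\bar w$, the same holds with $\pi_\pm$ exchanged. Therefore
$$\det(1-\cT_{a(z),a(w)})=|z-w|^2\,\Gamma(z,w)$$
with $\Gamma$ real analytic.

We claim that the semi-algebraic function $\Gamma(z,z)$ does not vanish identically on any disc. For $w=z$, the eigenvalue $1$ is algebraically simple, by Lemma \ref{lem:transfer}(iii) and because $\cT$ is a contraction. Let $\lambda(z,w)$ be its continuation. If $\Gamma(z,z)=0$, then $|1-\lambda|=o(|z-w|^2)$ as $w\to z$, and the matrix $\zeta$ of Lemma \ref{lem:transfer}(ii) can be chosen to tend to $E$. That lemma then gives, for every Hermitian $Y$,
$$|\det L_{a(w)}(Y)|^2=|\det L_{a(z)}(Y)|^2+o(|z-w|).$$
If this held at each point of a disc, the holomorphic function $\det L_{a(z)}(Y)$ would have constant modulus, hence be constant. This contradicts (F) and proves the claim.

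We remove the zeros of $\Gamma(z,z)$ and call $\cR$ what remains. Near $(z_0,z_0)$ with $z_0\in\cR$, we have $|1-\lambda|\asymp|z-w|^2$ and $|\lambda|\le1$. The other eigenvalues lie in the closed unit disc and stay away from $1$. Hence $|\det(1-s\cT)|\asymp1-s+|z-w|^2$. This proves (iii), and also shows that on a small disc, for all $j,k$,
\begin{equation}\label{small}
\|(1-s\cT_{a^j(z),a^k(w)})^{-1}\|+|\partial_s\cC_s(z,w)|\le\frac C{1-s+|z-w|^2}.
\end{equation}

\smallskip\noindent\emph{Non-composite polynomials.}
If $P$ is non-composite, then $z-P$ is irreducible in the free algebra for all but finitely many $z$ \cite{Vo}. For such $z\neq P(0)$, the polynomial $\det(z-P(X))$ in the entries of $X$ is irreducible for large $N$ \cite{HKV}. Each $\det L_{a^j(z)}$ is nonconstant for large $N$, by the proof of (F). So \eqref{factor} has a single factor, with $n_1=1$, which proves (iv).\qed

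\subsection{Removing the regularization}
From now on, all tuples are taken among the $a^j(z)$, with $z$ in a fixed compact subset of $\cR$. Let
$$\ell_a^\eta:=\tfrac12\log\det(L^*L+\eta^2),\qquad\text{so that}\qquad \ell_a^\eta-N\Phi_a^\eta=\tfrac12\re u_1(A_0+\ii\eta).$$
By \eqref{factor} and \eqref{U}, $h_N(z)=\sum_jn_j(\ell^0_{a^j(z)}-N\Phi^0_{a^j(z)})$. Also $|\Phi_a^\eta-\Phi_a^0|\le C\eta$.

Consider $\Psi^\eta=\exp\sum_l\gamma_l\ell_{a_{(l)}}^\eta$, with a bounded number of tuples $a_{(l)}$ and bounded exponents $\gamma_l\ge0$. For $N^{-D}\le\eta\le1$ and each real $p$, Proposition \ref{pr:uniform} gives
\begin{equation}\label{polymom}
\E(\Psi^\eta/\E\Psi^\eta)^p\le N^{C}.
\end{equation}

\begin{lem}\label{lem:wegner}
Let $\QQ$ be the probability measure with density $\Psi^\eta/\E\Psi^\eta$. For any $a$ and $T\ge1$,
$$\QQ(\ell_a^\eta-\ell_a^0\ge TN\eta)\le CT^{-c}+Ce^{-cN}.$$
Consequently $\frac12e^{-CN\eta}\le\E\Psi^0/\E\Psi^\eta\le1$. If $\eta=N^{-1-\ep}$ with $\ep>0$ fixed, this ratio is $1-O(N^{-c})$.
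\end{lem}

\begin{proof}
We use three properties of a polynomial $Q$ of degree at most $k$ in standard Gaussian variables:
\begin{equation}\label{CW}
\E|\nabla Q|^2\le k\E|Q|^2,\qquad (\E|Q|^p)^{1/p}\le C_{k,p}\E|Q|,\qquad \PP(|Q|\le\delta\E|Q|)\le Ck\delta^{1/k}.
\end{equation}
The first follows from the Hermite expansion and the second from hypercontractivity. The third, for real $Q$, is the Carbery--Wright inequality \cite{CW}.

Fix $\eta'\in(0,1]$ and take $W_\pm$ at $\eta'$. Condition on all entries except $\chi_{ik}=\sqrt N(X_i)_{1k}$, for $1\le i\le d$ and $1\le k\le N$, and their conjugates. Let $q$ be the vector of maximal minors of the $2mN\times mN$ matrix $\binom L{\eta'}$. It is holomorphic in $L$, it has degree at most $2m$ in $(\chi,\bar\chi)$, and $|q|^2=\det(L^*L+\eta'^2)$. Set
$$Y=\sum_{i,k}|\partial q/\partial\chi_{ik}|^2/|q|^2,$$
with Wirtinger derivatives for $k\ge2$. By \eqref{CW} and Markov's inequality, $\PP_\chi(Y\ge T)\le CT^{-c}$. Since $\Psi^\eta$ is a product of powers of positive polynomials of bounded degree in $(\chi,\bar\chi)$, \eqref{CW} also gives $\E_\chi(\Psi^\eta)^2\le C(\E_\chi\Psi^\eta)^2$. By the Cauchy--Schwarz inequality, $\QQ(Y\ge T)\le CT^{-c}$.

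Now $\partial q/\partial\chi_{ik}$ is the derivative of $\theta\mapsto q(L+\theta J)$ at $0$, for $J=N^{-1/2}a_i\otimes e_1e_k^*$, and
$$|\partial_\theta q|^2/|q|^2\ge\partial_\theta\partial_{\bar\theta}\log|q|^2=\Tr(J^*W_+JW_-).$$
Summing over $i$ and $k$, we get $Y\ge\sum_i\Tr\big(a_i^*(W_+)_{11}a_i\av{W_-}\big)$, where $(W_+)_{11}\in M_m$ is the first diagonal block. On $\mathcal G\cap\{\tr W_-\ge T\}$ with $T$ large, \eqref{flat} then gives $Y\ge cT\Tr(W_+)_{11}$.

This event and the measure $\QQ$ are invariant under unitary conjugation. After a Haar conjugation, $\Tr(W_+)_{11}$ is a nonnegative quadratic form of a uniform unit vector. Its mean is $\tr W_+=\tr W_-$, and its second moment is at most twice the square of its mean. By the Paley--Zygmund inequality, it exceeds half its mean with probability at least $1/8$. Hence
$$\QQ(\mathcal G,\ \tr W_-\ge T)\le8\,\QQ(Y\ge cT^2)\le CT^{-c}.$$

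Finally $\partial_\eta\ell_a^\eta=N\tr W_-$, so that $\ell_a^\eta-\ell_a^0\le N\eta\sum_{k\ge0}2^{-k}\tr W_-(2^{-k}\eta)$. Apply the last bound with the thresholds $2^{k/2}T/4$, and note that $\QQ(\mathcal G^c)\le Ce^{-cN}$ by \eqref{polymom}. This proves the first claim. For the others, take $T$ equal to a large constant and to $N^{\ep/2}$ respectively.
\end{proof}

\subsection{Estimates along the characteristics}
We write $t=1-s$. For $N^{-2}\le\eta\le1$ and $M=M(a,\eta)$, let
$$b_s=A_0+\ii\eta-t\cS[M]=M^{-1}+s\cS[M],\qquad y_s=\im b_s=\eta+t\cS[V],$$
so that $m_s(b_s)=M$. Put $G_s=G_s^\eta=(b_s+H_s)^{-1}$, $W_s=-\im G_s$ and $\Delta_s=\av{G_s}-M$. Then $G_0=M$, $G_1=(\cH+\ii\eta)^{-1}$ and
\begin{equation}\label{itoG}
dG=-G\,dH\,G+G\cS[\Delta]G\,ds .
\end{equation}
We still have $EGE=-G^*$. From $E(b_s+H_s)+(b_s+H_s)E=2\ii Ey_s$ and its free analogue, we get
\begin{equation}\label{ward}
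\Tr(Ey_s\Delta_s)=0,\qquad G_sEy_sG_s=-W_sE .
\end{equation}
For two tuples, the deterministic term in \eqref{locallaw} is $\vartheta=(1-s\cT^{\eta,\eta'}_{a,a'})^{-1}[M\xi M']$.

In the next two lemmas, $e$ is a vector and $J$ is a matrix. Both are $\mathcal F_s$-measurable and of norm at most one, and the estimates are uniform in their choice.

\begin{lem}\label{lem:outer}
If $a$ is outer and $\eta\le N^{-1/3}$, then $G_s=O_*(1)$, $\Delta_s\prec N^{-1}$ and $e^*(G_1-G_s)e\prec N^{-1/2}$.
\end{lem}

\begin{proof}
By \cite{HT}, the spectrum of a Hermitian GUE pencil is eventually contained in any neighborhood of the spectrum of its free limit. So by \eqref{fock} and Gaussian concentration, the least singular value of $b_s+H_s$ at $\eta=0$ exceeds $c$ with probability $1-Ce^{-cN}$. This is uniform in $(a,s)$ by compactness, and it extends to small $\eta$ since $b_s$ is Lipschitz in $\eta$. By \eqref{itoG}, $\Delta$ then has drift $O_*(\|\Delta\|)$ and bracket $O_*(N^{-2})$, and Gronwall's lemma applies. Lastly, $e^*Ge$ has drift $O_*(\|\Delta\|)$ and bracket $O_*(N^{-1})$.
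\end{proof}

If $a$ is bulk, then $y_s\asymp\eta_s:=\eta+t$. Hence, as long as $N\eta\ge c\log N$,
\begin{equation}\label{basic}
\|G_s\|\le\frac C{\eta_s},\qquad G_sG_s^*+G_s^*G_s\le\frac{CW_s}{\eta_s},\qquad \tr W_s=O_*(1),\qquad\Delta_s\prec\frac1{N\eta_s}.
\end{equation}

\begin{lem}\label{lem:bulk}
Let $a,a'$ be bulk tuples and $N^{-1+\ep}\le\eta=\eta'\le1$, with $\ep>0$ fixed.
\begin{itemize}
\item[(i)] $e^*W_1e\prec1+e^*W_se$.
\item[(ii)] $\tr J(G_1-G_s)\prec(N\eta)^{-1}$.
\item[(iii)] If $J$ is odd, then $\tr(W_1JW_1J^*)\prec t^{-1}+N^{-2}\eta^{-3}$.
\item[(iv)] Suppose that $\|(1-\cT_{a,a'})^{-1}\|\le\Lambda$, with $\Lambda\ge1$ and $\eta\Lambda\to0$. Then for every deterministic $2m\times2m'$ matrix $\xi$ of norm at most one, $\tr(W_s\xi W_s'\xi^*)\prec\Lambda+N^{-2}\eta^{-3}$.
\end{itemize}
\end{lem}

\begin{proof}
We use \eqref{itoG} and \eqref{basic}, and call $\sigma$ the running time.

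(i) The process $w=e^*W_\sigma e$ has drift at most $C\|\Delta\|w/\eta_\sigma$ and bracket density at most $Cw^2/(N\eta_\sigma^2)$. So the total bracket of $\log(1+w)$ and the integral of the positive part of its drift are both $\prec(N\eta)^{-1}$.

(ii) The drift is $\prec N^{-1}\eta_\sigma^{-2}$. The bracket density is at most $CN^{-2}\|GJG\|_2^2\prec N^{-2}\eta_\sigma^{-3}$.

For (iii) and (iv), we first consider $\Xi_\sigma=\tr(W_\sigma JW_\sigma'J^*)$ for a general $J$. Let $Q=JW'J^*\ge0$. The increment $dW$ contributes a drift at most $C\|\Delta\|\Xi/\eta_\sigma$, and a bracket density at most
$$CN^{-2}\|GQG\|_2^2\le CN^{-1}\tr(GQG^*)\tr(G^*QG)\le C\Xi^2/(N\eta_\sigma^2).$$
The same holds for $dW'$. The cross variation of $W$ and $W'$ is a linear combination of the four terms
$$\sum_i\Tr\big(A_i\av{G^\sharp JG'^\flat}A_i'\av{G'^\flat J^*G^\sharp}\big)d\sigma,\qquad G^\sharp\in\{G,G^*\},\quad G'^\flat\in\{G',G'^*\}.$$
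Suppose that $\av{G_\sigma\tilde JG_\sigma'}\prec k_\sigma$ for $\tilde J\in\{J,EJ,JE',EJE'\}$, with $k_\sigma$ deterministic. Since $G^*=-EGE$, the four terms are $\prec k_\sigma^2\,d\sigma$. Arguing as in (i) with $\log(B+\Xi)$, where $B=N^\delta(1+\int_s^1k_\sigma^2d\sigma)$ and $\delta>0$ is arbitrary, we obtain
\begin{equation}\label{Xi}
\sup_{\sigma\ge s}\Xi_\sigma\prec1+\Xi_s+\int_s^1k_\sigma^2\,d\sigma .
\end{equation}

(iv) We start from time $0$, with $J=\xi$. Since $\|\cT^{\eta,\eta}_{a,a'}-\cT_{a,a'}\|\le C\eta$, the bounds \eqref{locallaw} and \eqref{contr} allow us to take $k_\sigma=\min(\Lambda,(1-\sigma)^{-1})+N^{-1}\eta_\sigma^{-2}$ in \eqref{Xi}.

(iii) Let $\Theta=\av{G\tilde JG}$ with $\tilde J$ odd, and $\cT=\cT^{\eta,\eta}_{a,a}$. The drift of $\Theta$ is
$$\av{G\cS[\Theta]G}+\av{G\cS[\Delta]G\tilde JG}+\av{G\tilde JG\cS[\Delta]G}.$$
By \eqref{locallaw} and the trivial bound $\Theta\prec\eta_\sigma^{-1}$, it equals $(1-\sigma\cT)^{-1}\cT\Theta$ up to an error $\prec N^{-1}\eta_\sigma^{-3}$. The bracket density of $\Theta$ is $\prec N^{-2}\eta_\sigma^{-5}$. The main term cancels in the differential of $(1-\sigma\cT)\Theta_\sigma$, and $\Theta_s\prec t^{-1}$. Hence
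$$(1-\sigma\cT)\Theta_\sigma\prec k_\sigma:=t^{-1}+N^{-1}\eta_\sigma^{-2}.$$
By \eqref{ward}, $\Tr(Ey_\sigma\Theta_\sigma)=-\tr(\tilde JW_\sigma E)=0$, because $\tilde J$ is odd. So \eqref{stab}, with $y=y_\sigma/\eta_\sigma$, gives $\Theta_\sigma\prec k_\sigma$. As $\Xi_s\le\|W_s\|\tr W_s\prec t^{-1}$, we conclude by \eqref{Xi}.
\end{proof}

\subsection{Brackets of the exponential martingales}
Fix $\alpha\in(0,1/2)$ and set
$$\nu=\alpha/18,\qquad\ep=\nu/100,\qquad\eta_*=N^{-1-\ep},\qquad t_0=N^{-1+3\nu},\qquad s_0=1-t_0 .$$
A \emph{weight} is a variable $\Psi=\exp\sum_l\gamma_l\ell_{a_{(l)}}^{\eta_*}$ as in \eqref{polymom}. For two weights, put
$$\cC_s(\Psi,\Psi')=\sum_{l,l'}\gamma_l\gamma_{l'}'\,\cC_s(a_{(l)},a'_{(l')}).$$
We say that they are \emph{separated} if $\|(1-\cT_{a_{(l)},a'_{(l')}})^{-1}\|\le N^{1-\alpha}$ for all $l,l'$. Let $\cE_s^\Psi=\E_s\Psi/\E\Psi$ and $\E_s^\Psi[\,\cdot\,]=\E_s[\Psi\,\cdot\,]/\E_s\Psi$. The differential of $\ell_a^{\eta}$ with respect to $X$ is $\frac12\Tr(\re G_1^\eta\,dH)$. So the Clark--Ocone formula gives $d\cE^\Psi=\cE^\Psi d\cN^\Psi$, where
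$$
\cN_s^\Psi=\sum_l\frac{\gamma_l}2\int_0^s\Tr\big(Z_\sigma^{(l)}dH_\sigma^{(l)}\big),\qquad Z_s=\E_s^\Psi\big[\re G_1^{\eta_*}\big],
$$
and the superscript $(l)$ refers to the tuple $a_{(l)}$. The following estimate is the core of the paper.

\begin{propo}\label{pr:key}
Let $\Psi,\Psi'$ be weights. If $s\le s_0$, or if $s\le1$ and the weights are separated, then
$$\frac d{ds}[\cN^\Psi,\cN^{\Psi'}]_s-\partial_s\cC_s(\Psi,\Psi')\prec\frac{N^{-\ep}}{t+t_0}.$$
\end{propo}

\begin{proof}
By bilinearity, it is enough to compare $\frac14\cB(Z_s,Z_s')$ with
$$\partial_s\cC_s(a,a')=\tfrac14\re\Tr\big(\cT_{a,a'}(1-s\cT_{a,a'})^{-1}\big)$$
for one pair of tuples. By \eqref{polymom} and the inequalities of Jensen and H\"older, $\E\,\E_s^\Psi1_B\le N^C\PP(B)^{1/3}$ for any event $B$. This yields a transfer principle:
\begin{equation}\label{tilt}
\text{if }\xi\prec\zeta,\ |\xi|\le N^C,\text{ and }\zeta\ge N^{-C}\text{ is $\mathcal F_s$-measurable, then }\ \E_s^\Psi|\xi|\prec\zeta .
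\end{equation}

\smallskip\noindent\emph{Step 1: a priori bounds.}
Let $a$ be bulk. Apply Lemma \ref{lem:bulk}(i) and \eqref{tilt} to an $\mathcal F_s$-measurable unit vector which maximizes $e^*(\E_s^\Psi W_1)e/e^*(1+W_s)e$. For $N^{-1+\ep}\le\eta\le1$, we get the matrix inequality
\begin{equation}\label{dom}
\E_s^\Psi W_1^\eta\le\chi\,(1+W_s^\eta),\qquad\text{with a scalar }\chi\prec1 .
\end{equation}
By functional calculus, $|G_1^{\eta_*}|\le CN^{2\ep}(1+\sum_\eta W_1^\eta)$, where $\eta$ runs over the numbers $2^kN^{-1+\ep}\le1$, $k\ge0$. Hence
\begin{equation}\label{apriori}
\|Z_s\|\prec N^{2\ep}/t,\qquad \|Z_s\|_1\le\E_s^\Psi\tr|G_1^{\eta_*}|\prec N^{2\ep}.
\end{equation}
If $a$ is outer, put $R_s=\re G_s^\eta$ with $\eta=N^{-1/3}$. Lemma \ref{lem:outer}, the resolvent identity and \eqref{tilt} give in the same way $\|Z_s-R_s\|\prec N^{-1/3}$ and $\|Z_s\|\prec1$.

\smallskip\noindent\emph{Step 2: times $s\le s_0$.}
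Let $a$ be bulk. Put $\eta_1=N^{-1+\nu/4}$, $\eta_2=N^{-1+\nu}$ and $R_s=\re G_s^{\eta_1}$. We claim that
\begin{equation}\label{ZR}
\|Z_s-R_s\|_1\prec N^{\ep-\nu/4}.
\end{equation}
The matrix $J=\operatorname{sign}(Z_s-R_s)$ is Hermitian, odd and $\mathcal F_s$-measurable, and
$$\|Z_s-R_s\|_1=\E_s^\Psi\re\tr J(G_1^{\eta_*}-G_1^{\eta_1})+\E_s^\Psi\re\tr J(G_1^{\eta_1}-G_s^{\eta_1}).$$
The second trace is $\prec N^{-\nu/4}$ by Lemma \ref{lem:bulk}(ii). For the first, let $(\lambda_k,\psi_k)$ be the eigenvalues and orthonormal eigenvectors of $\cH$. Then
$$|\re\tr J(G_1^{\eta_*}-G_1^{\eta_1})|\le N^\ep\sum_kp_k|\psi_k^*J\psi_k|,\qquad p_k=\frac{\eta_1^2}{\lambda_k^2+\eta_1^2}.$$
Since $t\ge t_0$, Lemma \ref{lem:bulk}(iii) at $\eta_2$ gives
$$\sum_{|\lambda_k|\le\eta_2}|\psi_k^*J\psi_k|^2\le4N\eta_2^2\tr(W_1^{\eta_2}JW_1^{\eta_2}J)\prec N^{-\nu}.$$
As $\sum_kp_k=N\eta_1\tr W_1^{\eta_1}\prec N^{\nu/4}$, the indices with $|\lambda_k|\le\eta_2$ contribute $\prec N^{-\nu/4}$ to the sum. The others contribute at most $2N\eta_1^2\eta_2^{-1}\tr W_1^{\eta_2}\prec N^{-\nu/2}$. By \eqref{tilt}, this proves \eqref{ZR}.

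For tuples of any type, Step 1 and \eqref{ZR} now give
$$\cB(Z_s,Z_s')-\cB(R_s,R_s')\prec N^{3\ep-\nu/4}/t.$$
Even matrices do not contribute to $\cB$, so we may replace $R_s$ and $R_s'$ by the full resolvents. By \eqref{Btrace} and \eqref{locallaw},
\begin{equation}\label{BGG}
\cB(G_s^\eta,G_s'^{\eta'})=\Tr\big(\cT^{\eta,\eta'}(1-s\cT^{\eta,\eta'})^{-1}\big)+O_*\Big(\frac{\log N}N\big(\|y_s^{-1}\|^2+\|y_s'^{-1}\|^2\big)\Big).
\end{equation}
Here the error is $\prec(Nt^2)^{-1}+N^{-1/3}$. Replacing $\eta$ and $\eta'$ by $0$ in the main term costs $C\eta_1/t^2$ if both tuples are bulk, and $CN^{-1/3}$ otherwise. For $t\ge t_0$, all these errors are $\prec N^{-\ep}/t$.

\smallskip\noindent\emph{Step 3: times $s\ge s_0$, for separated weights.}
By \eqref{contr}, $|\partial_s\cC_s(a,a')|\le CN^{1-\alpha}$. As $1/t_0=N^{1-\alpha/6}$, it suffices to show that $\cB(Z_s,Z_s')\prec N^{1+2\ep-\alpha/3}$. If one tuple is outer, Step 1 gives $\cB(Z_s,Z_s')\prec N^{2\ep}$.

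Suppose that both tuples are bulk, and let $\eta=N^{-1+\alpha/3}$. Write $Z_s=Q+\tilde Q$, with
$$Q=\E_s^\Psi\big[1_{|\cH|\le\eta}\re G_1^{\eta_*}\big],$$
and decompose $Z_s'$ likewise. We have $\|\tilde Q\|\le1/\eta$, and $\|Q\|_1+\|\tilde Q\|_1\prec N^{2\ep}$ by \eqref{apriori}. So the terms containing $\tilde Q$ or $\tilde Q'$ are $\prec N^{2\ep}/\eta$, as required.

By \eqref{dom}, $\pm Q\le F:=2\chi(\eta/\eta_*)(1+W_s^\eta)$. Hence $Q=F^{1/2}KF^{1/2}$ with $\|K\|\le1$, and likewise for $Q'$. By \eqref{Btrace}, the Cauchy--Schwarz inequality and Lemma \ref{lem:bulk}(iv),
$$|\cB(Q,Q')|\le C\max_\xi\tr(F\xi F'\xi^*)\prec N^{2\ep}(N\eta)^2\big(N^{1-\alpha}+N^{-2}\eta^{-3}\big)=2N^{1+2\ep-\alpha/3},$$
where $\xi$ runs over the matrix units.
\end{proof}

The difference estimated in Proposition \ref{pr:key} is always at most $N^C$. So the estimate can be integrated in time and, by \eqref{polymom}, used inside expectations. First, in its range of validity,
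\begin{equation}\label{bracket}
[\cN^\Psi,\cN^{\Psi'}]_s-\cC_s(\Psi,\Psi')\prec N^{-\ep}.
\end{equation}
Second, let $s\le s'$ be in this range and $B\in\mathcal F_s$. It\^o's formula and Gronwall's lemma give, for every $D$,
\begin{equation}\label{gron}
\E\big[1_B\cE_{s'}^\Psi\cE_{s'}^{\Psi'}\big]=\big(1+O(N^{-c})\big)e^{\cC_{s'}(\Psi,\Psi')-\cC_s(\Psi,\Psi')}\,\E\big[1_B\cE_s^\Psi\cE_s^{\Psi'}\big]+O(N^{-D}).
\end{equation}
In the same way, for $p>1$ and $s\le s_0$,
\begin{equation}\label{pmom}
\E(\cE_s^\Psi)^p\le C\exp\Big(\frac{p(p-1)}2\cC_s(\Psi,\Psi)\Big).
\end{equation}

\subsection{Proof of Theorem \ref{th:moments}}
For separated weights, \eqref{gron} with $s=0$ and $s'=1$ reads
\begin{equation}\label{fact}
\E[\Psi\Psi']=\big(1+O(N^{-c})\big)\,e^{\cC_1(\Psi,\Psi')}\,\E\Psi\,\E\Psi' .
\end{equation}
By Lemma \ref{lem:wegner}, this remains true with $\eta_*$ replaced by $0$. To a point $z$ and an exponent $\gamma$ we associate the weight
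$$\Psi_z=\exp\Big(\gamma\sum_jn_j\ell^{\eta_*}_{a^j(z)}\Big).$$
Under either assumption of (ii), the weights $\Psi_{z_l}$ are pairwise separated for large $N$; on a small disc this follows from \eqref{small}. So (ii) follows from \eqref{fact} by induction on $k$.

Distinct factors at the same point are separated too, with $\cC_1$ bounded. So for (i), it suffices to show that $\E\exp\gamma(\ell_a^0-N\Phi_a^0)$ is $N^{\gamma^2/8+o(1)}$ for a bulk tuple and $N^{o(1)}$ for an outer one. Fix $\delta>0$ and let $\eta=\delta N^{-1}\log N$. By Lemma \ref{lem:wegner}, replacing $0$ by $\eta$ changes this expectation by a factor $N^{O(\delta)}$, where the implied constant does not depend on $\delta$. In what follows, constants may depend on $\delta$. By \eqref{itou},
\begin{equation}\label{decomp}
\ell_a^\eta-N\Phi_a^\eta=\mathcal M_1-\frac N4\re\int_0^1\Tr(\Delta_s\cS[\Delta_s])\,ds,\qquad d\mathcal M=\tfrac12\Tr(\re G\,dH).
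\end{equation}
If $a$ is outer, Lemma \ref{lem:outer} shows that the second term and $[\mathcal M]_1$ are $O_*(1)$.

Let $a$ be bulk and $\cT=\cT_{a,a}^{\eta,\eta}$. By \eqref{itoG} and \eqref{locallaw}, the process $(1-s\cT)\Delta_s$ starts at $0$, has drift $O_*(\|\Delta_s\|N^{-1}\eta_s^{-2}\log N)$, and has bracket $O_*((N\eta_s)^{-2})$ at time $s$. Its norm is at least $c\|\Delta_s\|$, by \eqref{ward} and \eqref{stab}. Since $\int_0^1N^{-1}\eta_s^{-2}\log N\,ds\le1/\delta$, Gronwall's lemma gives, for all $s$,
$$\Delta_s=O_*\Big(\frac{\sqrt{\log N}}{N\eta_s}\Big).$$
So the second term of \eqref{decomp} is again $O_*(1)$. To compute the bracket, we use \eqref{BGG} for $t\ge\eta$, where replacing $\eta$ by $0$ in the main term costs $C\eta/t^2$. For $t\le\eta$ we use $\cB(G,G)=O_*(1/\eta)$. This gives
$$[\mathcal M]_1=\cC_{1-\eta}(a,a)+O_*(1)=\tfrac14\log(1/\eta)+O_*(1).$$

In both cases, stop $\mathcal M$ if its bracket reaches $\log N$. Then $\exp(\gamma\mathcal M_1-\frac{\gamma^2}2[\mathcal M]_1)$ has mean one and second moment at most $N^{\gamma^2}$. By this bound and Proposition \ref{pr:uniform}, an exceptional event of probability $N^{-D}$ with $D$ large is negligible in our expectations. Hence $\E\exp\gamma(\ell_a^\eta-N\Phi_a^\eta)$ is of order $\eta^{-\gamma^2/8}$ in the bulk case and of order one in the outer case. As $\delta$ is arbitrary, (i) is proved.\qed

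\subsection{Proof of Theorem \ref{th:chaos}}
Choose $q<1$ larger than all the values of $\kappa\gamma^2/8$ on $\mathcal O\cap\cR$, and then $\alpha>0$ with $q+3\alpha<1$. Write $\cE_s(z)=\cE_s^{\Psi_z}$. By Lemma \ref{lem:wegner}, uniformly on compact subsets of $\cR$,
$$\E\Big|\cE_1(z)-\frac{e^{\gamma h_N(z)}}{\E e^{\gamma h_N(z)}}\Big|\longrightarrow0.$$
All our measures have mean at most $dz$, and $\cR$ has full measure. So it suffices to prove that $\int\phi\,\cE_1dz$ converges in law to $\mu_\gamma(\phi)$, and that $\E\mu_\gamma(\phi)=\int\phi\,dz$, for $\phi$ continuous with compact support in $\mathcal O\cap\cR$.

By \eqref{bracket} and the central limit theorem for continuous martingales, the finite-dimensional marginals of $(\gamma^{-1}\cN_s^{\Psi_z})_{s<1,z\in\cR}$ converge to those of a centered Gaussian process with covariance $\cC_{s\wedge s'}(z,w)$. In particular $\mathfrak h$ exists. For fixed $s<1$, \eqref{gron} shows that $\E\cE_s(z)\cE_s(w)$ converges locally uniformly to the continuous function $e^{\gamma^2\cC_s(z,w)}$. We may thus approximate $\int\phi\,\cE_sdz$ in $L^2$ by Riemann sums. So it converges in law to $\mu_{\gamma,s}(\phi)$, jointly for finitely many $s<1$.

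It remains to prove that
\begin{equation}\label{goal}
\lim_{s\uparrow1}\limsup_{N\to\infty}\E\Big|\int\phi\,(\cE_1-\cE_s)\,dz\Big|=0 .
\end{equation}
Indeed, by Jensen's inequality and Fatou's lemma, \eqref{goal} shows that $\mu_{\gamma,s}(\phi)$ is Cauchy in $L^1$. It also allows us to exchange the limits in $s$ and $N$.

By a partition of unity, we may assume that $|\phi|\le1$ and that $\phi$ is supported in a small disc $D\subset\mathcal O$. With $\lambda=\kappa\gamma^2/8<q$, we have $\cC_\sigma(\Psi_z,\Psi_z)=-2\lambda\log(1-\sigma)+O(1)$ on $D$. Fix $s<1$ and define
$$\rho_z=\inf\{\sigma\in[s,s_0]:\ \cE_\sigma(z)\ge(1-\sigma)^{-q}\},\qquad\hat\cE_\sigma(z)=\cE_{\sigma\wedge\rho_z}(z),$$
with $\inf\emptyset=\infty$.

\smallskip\noindent\emph{The cost of stopping.}
Choose $p>1$ with $\lambda p<q$. On the event $\{t/2\le1-\rho_z\le t\}$, we have $\cE_{\rho_z}\le t^{q(p-1)}\cE_{\rho_z}^p$. By optional stopping and \eqref{pmom}, this event contributes at most $Ct^{(p-1)(q-\lambda p)}$ to $\E[\cE_{\rho_z};\rho_z<\infty]$. Summing over dyadic values of $t$,
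\begin{equation}\label{g1}
\E|\cE_1(z)-\hat\cE_1(z)|\le2\E[\cE_{\rho_z}(z);\rho_z<\infty]\le C(1-s)^c .
\end{equation}

\smallskip\noindent\emph{From time $s$ to time $s_0$.}
Let $v_\phi(\sigma)=\E(\int_D\phi\,\hat\cE_\sigma dz)^2$. Before stopping, $\cE_\sigma(w)\le(1-\sigma)^{-q}$, while $\E\cE_\sigma(z)=1$. So Proposition \ref{pr:key} and \eqref{small} give
\begin{align*}
v_\phi'(\sigma)&\le\iint_{D^2}\frac{C(1-\sigma)^{-q}}{1-\sigma+|z-w|^2}\,dz\,dw+\frac{N^{-\ep/2}}{1-\sigma}v_1(\sigma)+\frac1N\\
&\le C(1-\sigma)^{-q}\log\frac2{1-\sigma}+\frac{N^{-\ep/2}}{1-\sigma}v_1(\sigma).
\end{align*}
The first term is integrable because $q<1$. Taking $\phi=1$, Gronwall's lemma shows that $v_1$ is bounded on $[s,s_0]$, uniformly in $N$. So the integral of the second term tends to $0$. By orthogonality of martingale increments,
\begin{equation}\label{g2}
\limsup_N\E\Big(\int\phi\,(\hat\cE_{s_0}-\cE_s)\,dz\Big)^2=\limsup_N\big(v_\phi(s_0)-v_\phi(s)\big)\le C(1-s)^c .
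\end{equation}

\smallskip\noindent\emph{From time $s_0$ to time $1$.}
Put $Y(z)=\hat\cE_1(z)-\hat\cE_{s_0}(z)=1_{\rho_z=\infty}(\cE_1(z)-\cE_{s_0}(z))$. If $|z-w|\ge N^{-1/2+\alpha}$, the two weights are separated, and $|\cC_1(z,w)-\cC_{s_0}(z,w)|\le N^{-\alpha}$ by \eqref{small}. Then \eqref{gron} with $B=\{\rho_z=\rho_w=\infty\}$ gives
$$|\E Y(z)Y(w)|\le CN^{-c}\,\E\hat\cE_{s_0}(z)\hat\cE_{s_0}(w)+N^{-1}.$$
The integral over these pairs is at most $CN^{-c}v_1(s_0)+C/N$, which tends to $0$.

For the other pairs, we bound $\E Y(z)^2$. Let $\Psi=\Psi_z$; then $\Psi^2$ is also a weight. By \eqref{bracket} and bilinearity, $\cN^{\Psi^2}-2\cN^\Psi$ has bracket $\prec N^{-\ep}$ at time $s_0$. Therefore
$$\log\cE_{s_0}^{\Psi^2}=2\log\cE_{s_0}^\Psi-\cC_{s_0}(\Psi,\Psi)+O_*(1).$$
Theorem \ref{th:moments}(i) and Lemma \ref{lem:wegner} give $\E\Psi^2/(\E\Psi)^2=N^{2\lambda+o(1)}$. Hence
$$\E_{s_0}\cE_1(z)^2=\frac{\E\Psi^2}{(\E\Psi)^2}\,\cE_{s_0}^{\Psi^2}\prec(Nt_0)^{2\lambda}\cE_{s_0}(z)^2\le N^{\alpha/3}\cE_{s_0}(z)^2 .$$
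On $\{\rho_z=\infty\}$ we have $\cE_{s_0}(z)\le N^q$, so that $\E Y(z)^2\le CN^{q+\alpha}$. The remaining pairs have measure $O(N^{-1+2\alpha})$, and $q+3\alpha<1$. Thus $\E(\int\phi\,Ydz)^2\to0$. Together with \eqref{g1} and \eqref{g2}, this proves \eqref{goal}.\qed

\subsection{Proof of Theorem \ref{th:max}}
Let $\gamma_c=\sqrt{8/\kappa}$ and $I_\gamma=\int_De^{\gamma h_N}dz$. Near $D$ the function $U$ is smooth, so the Laplacian of $h_N$ is at least $-CN$. The sub-mean inequality and Jensen's inequality give
\begin{equation}\label{submean}
e^{\gamma h_N(z)}\le CN\int_{|w-z|\le N^{-1/2}}e^{\gamma h_N(w)}dw .
\end{equation}
By Theorem \ref{th:moments}(i) on a slightly larger disc, $\E e^{\gamma_c\max_Dh_N}\le N^{2+o(1)}$. Since $2/\gamma_c=\sqrt{\kappa/2}$, this gives the upper bound on the maximum.

Let $\gamma<\gamma_c$, and let $\phi\ge0$ be a nonzero continuous function supported inside $D$. For $s<1$ the field $\mathfrak h_s$ has a smooth covariance, so it is bounded on $D$. Hence $\{\mu_\gamma(\phi)>0\}$ is a tail event for the increments of $\mathfrak h$. It has positive probability, and thus probability one. Theorems \ref{th:chaos} and \ref{th:moments}(i) then give $I_\gamma=N^{\kappa\gamma^2/8+o(1)}$ in probability.

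For $\gamma'<\gamma$ we have
\begin{equation}\label{ratio}
I_\gamma\le e^{(\gamma-\gamma')\max_Dh_N}I_{\gamma'} .
\end{equation}
For $\gamma<\gamma_c$, this yields $\max_Dh_N\ge(\kappa(\gamma+\gamma')/8-o(1))\log N$. Letting $\gamma,\gamma'\uparrow\gamma_c$ gives the lower bound on the maximum.

Finally let $\gamma\ge\gamma_c$. The upper bound on $I_\gamma$ follows from \eqref{ratio} with $\gamma'\uparrow\gamma_c$. The lower bound follows from \eqref{submean}, applied at a maximum point of $h_N$ in a smaller disc.\qed

\subsection{Proof of Corollary \ref{cor:meso}}
We first check that $\E|h_N(z)|^p\le C_p\log^pN$ near $z_0$. Take $\eta=N^{-D}$. For $\ell_a^\eta-N\Phi_a^0$, this bound follows from Proposition \ref{pr:uniform}. By Lemma \ref{lem:wegner} with $\Psi=1$, we have $\ell_a^\eta-\ell_a^0\le1$ outside an event of probability $CN^{-c(D-1)}$, where $c$ does not depend on $D$. The last inequality of \eqref{CW} for $|\det L|^2$, together with Markov's inequality, shows that $\ell_a^0$ is within $C_pN^2$ of a constant in every $L^p$. Hence it is within $C_pN^2$ of $N\Phi_a^0$, and the exceptional event is negligible for large $D$.

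Fix $k$, and let $z_1,\dots,z_k$ be points near $z_0$ at mutual distances at least $N^{-1/2+\alpha/2}$. Take $\gamma=N^{-\delta}$ with $\delta>0$ small, and put
$$w_l=e^{\gamma h_N(z_l)}/\E e^{\gamma h_N(z_l)},\qquad \bar h=h_N-\E h_N .$$
By the bound above and Theorem \ref{th:moments}(i), $(w_l-1)/\gamma=\bar h(z_l)+O(\gamma\log^2N)$ in every $L^p$. Theorem \ref{th:moments}(ii) and inclusion--exclusion give
$$\E\prod_{l=1}^k(w_l-1)=\sum_{\mathfrak g}\ \prod_{\{l,l'\}\in\mathfrak g}\big(e^{\gamma^2\cC_1(z_l,z_{l'})}-1\big)+O(N^{-c}),$$
where $\mathfrak g$ runs over the graphs on $\{1,\dots,k\}$ without isolated vertex. Dividing by $\gamma^k$ and taking $k\delta<c$, we obtain
$$\E\prod_{l=1}^k\bar h(z_l)=\sum_{\pi\text{ pairing}}\ \prod_{\{l,l'\}\in\pi}\cC_1(z_l,z_{l'})+O(N^{-c'}).$$

Let $2\pi\phi_N$ be the Laplacian of $z\mapsto f((z-z_0)/\delta_N)$. The centered linear statistic equals $\int\phi_N\bar h\,dz$, and $\int|\phi_N|$ is constant. The configurations in which two points are closer than $N^{-1/2+\alpha/2}$ have mass $O(N^{-\alpha})$ for $|\phi_N|^{\otimes k}$. Their contribution to either side of the last display therefore tends to $0$. So the moments of the statistic converge to those of a centered Gaussian variable with variance
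$$\lim_N\iint\phi_N(z)\phi_N(w)\,\cC_1(z,w)\,dz\,dw=\frac{\kappa(z_0)}{4\pi}\int|\nabla f|^2dz .$$
In the last equality we used Proposition \ref{pr:structure}(iii) and $\int\phi_N=0$.\qed

\section*{Appendix: a lower bound on vectors of low rank}

We identify $\C^m\otimes\C^N$ with the space of $m\times N$ matrices, with the Hilbert--Schmidt norm $|\cdot|$. Then $Lv=v+\sum a_ivX_i^{T}$. The following lemma adapts the dimension count of \cite{Han1} to GUE matrices.

\begin{lem}\label{lem:net}
Uniformly for $a$ in a compact set of irreducible tuples, with probability at least $1-Ce^{-cN}$, we have $|Lv|\ge c|v|$ for all $v$ of rank at most $m-1$.
\end{lem}

\begin{proof}
We work on the event $\{\max_i\|X_i\|\le3\}$, where $\|L\|\le C$, and argue by induction on the rank $k\le m-1$. Let $v$ have rank $k\geq 1$ and $|v|=1$. If its $k$-th singular value is at most a small constant $\beta$, we approximate $v$ by a matrix of rank $k-1$ and use the induction hypothesis. So suppose that this singular value exceeds $\beta$. Let $\Sigma=\sum a_ivv^*a_i^*$, and let $\delta>0$ be a small constant.

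Suppose first that the $(k+1)$-th largest eigenvalue of $\Sigma$ is smaller than $\delta^2$. Let $\Pi'$ be the projection onto its top $k$ eigenvectors, and $\Pi$ the projection onto the range of $v$. Then $\|(1-\Pi')a_iv\|\le\delta$. If $|Lv|\le\delta$, we also get $\|(1-\Pi')v\|\le C\delta$. As $\Pi$ and $\Pi'$ have the same rank,
$$\|\Pi-\Pi'\|=\|(1-\Pi')\Pi\|\le C\delta/\beta,\qquad\text{hence}\qquad \|(1-\Pi)a_i\Pi\|\le C\delta/\beta$$
for all $i$. For small $\delta$, this is impossible by irreducibility and compactness of the Grassmannian. So $|Lv|>\delta$ for all such $v$.

Consider now a fixed $v$ among the remaining ones. Restrict $Lv$ to the kernel of $v$ in $\C^N$. In an orthonormal basis of this kernel, we get $N-k$ independent complex Gaussian columns with covariance $\Sigma/N$. Hence
$$\PP(|Lv|\le2\theta)\le(C\theta/\delta)^{2(k+1)(N-k)}.$$
The set of these $v$ contains a net of mesh $\theta/C$ with at most $(C'/\theta)^{2k(N+m)}$ elements. For a small constant $\theta$ and large $N$, the union bound is at most $e^{-N}$. Outside this event, $|Lv|\ge\theta$ on the whole set.
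\end{proof}

Approximating an arbitrary $v$ by a matrix of rank $m-1$, we deduce that, with probability at least $1-Ce^{-cN}$,
$$|v|^2\,1_m\le C\big(vv^*+|Lv|^2\,1_m\big)\qquad\text{for all }v,$$
and likewise for $L^*=L_{a^*}(X)$. We call $\mathcal G$ the event on which these two inequalities hold. It is invariant under unitary conjugation. Let $v_k$ be the right singular vectors of $L$, with singular values $\varsigma_k$. Then
$$\av{W_-}=\frac1N\sum_k\frac\eta{\varsigma_k^2+\eta^2}\,v_kv_k^* .$$
Summing the inequality with these weights gives $(\tr W_-)1_m\le C(\av{W_-}+m\eta)$. The same holds for $W_+$, and $\tr W_+=\tr W_-$. This proves \eqref{flat}.

\end{document}
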